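# Local $C^0$-rigidity of coisotropic submanifolds and their characteristic foliations in contact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitroglou Rizell and Sullivan proved that the smooth image of a properly embedded Legendrian under a compactly supported contact homeomorphism is Legendrian. We extend this to coisotropic submanifolds of arbitrary contact manifolds, and to homeomorphisms that are only locally limits of contact embeddings, with no condition on conformal factors. We show that the singular set and every characteristic leaf are preserved in all dimensions, and we answer a question of Serraille and Stokić on the orientation of the leaves. For Legendrians we also prove rigidity at a single point of differentiability and invariance of the Maslov class.

## 1. Introduction

Let $(M,\xi)$ and $(M',\xi')$ be contact manifolds of dimension $2n+1\ge3$, not necessarily compact or coorientable. Submanifolds are embedded and without boundary. They need not be proper, and they are smooth unless stated otherwise.

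A homeomorphism $\varphi:M\to M'$ is **locally contact** if every point has a neighbourhood on which $\varphi$ is a uniform limit of contact embeddings. Every contact homeomorphism (a homeomorphism that is a $C^0$-limit of contactomorphisms) is locally contact.

A submanifold $C$ is **coisotropic** [Hu] if, for every $x\in C$, the symplectic orthogonal $\mathcal K_x=(T_xC\cap\xi_x)^\perp\subset\xi_x$ lies in $T_xC$. Legendrians are the coisotropic submanifolds of dimension $n$. A point $x$ is **singular** if $T_xC\subset\xi_x$, and **regular** otherwise.

Write $X_h$ for the contact vector field of a function $h$ with respect to a local contact form. The fields $X_h$ with $h|_C=0$ span $\mathcal K$. Two points of $C$ lie on the same **characteristic leaf** if they are joined by a finite chain of trajectories of such fields.

### Previously known results

The model is the theorem of Humilière, Leclercq and Seyfaddini [HLS]: symplectic homeomorphisms preserve coisotropic submanifolds and their leaves when the image is smooth. It does not transfer to contact manifolds, because conformal factors need not stay bounded. For smooth images under contact homeomorphisms, the following was known.

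- Dimitroglou Rizell and Sullivan [DS1, Theorem A] proved that properly embedded Legendrians go to Legendrians, if the approximating contactomorphisms are supported in a fixed compact set. In dimension 3, the image of a Legendrian knot is contactomorphic to it [DS2].
- Usher [U], improving on Rosen and Zhang [RZ], proved that coisotropics go to coisotropics under a uniform local lower bound on the conformal factors.
- Asano, Ike, Kuo and Li [AIKL] removed the uniform bound for contactomorphisms of **cosphere bundles**. For the identity component, they also proved invariance of the Maslov data and of the sheaf category of a Legendrian. An appendix treats certain local and Hausdorff limits of Legendrians. They conjectured invariance of the Lagrangian Gauss map in general contact manifolds.
- Serraille and Stokić [SS] proved that singular points and leaves of surfaces in **dimension 3** are preserved. They asked whether the orientation of the leaves can be reversed [SS, Question 1].

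### New results

**Theorem A.** *Let $\varphi:M\to M'$ be locally contact, let $C\subset M$ be coisotropic, and put $C'=\varphi(C)$.*

1. *If $g,h$ are locally defined $C^1$ functions vanishing on $C'$, then $dg(X_h)=0$ on $C'$. In particular, if $C'$ is a $C^1$ submanifold, then it is coisotropic.*
2. *If $C'$ is smooth, then $\varphi$ maps the singular set of $C$ onto that of $C'$. It maps every characteristic leaf of $C$, regular or singular, onto a characteristic leaf of $C'$.*

Part (1) contains the rigidity theorems of [DS1], [U] and [AIKL, Theorem 1.1]. Part (2) extends the foliation theorem of [SS] to all dimensions. Like [AIKL, Theorem 1.1], part (1) is incompatible with the flexibility of Legendrian discs claimed in the preprint [St].

If $\xi$ and $\xi'$ are cooriented, call $\varphi$ **positive** (respectively **negative**) if the local approximations can be chosen to preserve (respectively reverse) coorientations. If $\dim C=n+1$, the regular leaves have codimension one in $C$ and are cooriented by the contact form.

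**Theorem B.** *Let $M$ be connected and $\xi,\xi'$ cooriented. A locally contact homeomorphism $\varphi$ is either positive or negative, and not both. If $C$ is coisotropic of dimension $n+1$ with smooth image, then $\varphi$ preserves the coorientation of the regular leaves if it is positive, and reverses it if it is negative.*

This answers [SS, Question 1]. Let $C$ be an oriented surface in dimension 3, and orient $C'$ by $\varphi$. Then a limit of coorientation-preserving contactomorphisms preserves the oriented characteristic foliation.

**Theorem C.** *Let $\varphi$ be locally contact, $\Lambda$ Legendrian, and $y\in\varphi(\Lambda)$. Let $j:(\mathbb R^n,0)\to(\varphi(\Lambda),y)$ be a germ of homeomorphism which, as a map to $M'$, is differentiable at $0$ with injective differential. Then $dj_0(\mathbb R^n)\subset\xi'_y$.*

By Rademacher's theorem, a Lipschitz submanifold $\varphi(\Lambda)$ is therefore tangent to $\xi'$ almost everywhere. Also, if $\varphi$ is differentiable at a single point $x$ with invertible differential, then $d\varphi_x(\xi_x)=\xi'_{\varphi(x)}$, because every vector of $\xi_x$ is tangent to a Legendrian.

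**Theorem D.** *Let $\Lambda\subset M$ be a closed Legendrian. Let $\varphi:M\to M'$ be a homeomorphism which, on a neighbourhood of $\Lambda$, is a uniform limit of contact embeddings $\varphi_k$. Suppose that $K=\varphi(\Lambda)$ is smooth, and identify a neighbourhood of the Legendrian $K$ with a neighbourhood of the zero section of $J^1K$.*

*Then for large $k$ the Maslov class of $\varphi_k(\Lambda)\subset J^1K$, relative to the vertical polarization, vanishes. If $n\le2$, its stable Gauss map to $U/O$ is null-homotopic.*

So the Maslov class is invariant in every contact manifold, and the Gauss map conjecture of [AIKL] holds for closed Legendrian surfaces. We do not settle whether $\Lambda$ and $K$ are contactomorphic when $n>1$.

### Method

We test the image of a Legendrian against small Legendrian unknots. Their mod 2 linking number survives $C^0$-limits, and it is also the parity of the rank of a generating family homology group. Everything happens in one Darboux chart. Hamiltonians are never conjugated by the approximating maps, so conformal factors do not enter.

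Proposition 4 is modelled on Usher's local rigidity [U]. Hamiltonians vanishing on a submanifold are used in [RZ, DS1], and degree arguments prevent collapse in a limit in [G, DS3]. The homology groups are Traynor's [T], and their monotonicity goes back to [CFP, CN].

## 2. Preliminaries

On $\mathbb R^{2n+1}=J^1\mathbb R^n$ we use $\alpha=dz-p\cdot dq$, and we identify each contact plane with $\mathbb R^{2n}$ by projection. Then

$$X_h=-h_p\cdot\partial_q+(h_q+p\,h_z)\cdot\partial_p+(h-p\cdot h_p)\,\partial_z,\qquad dh(X_h)=h\,h_z. \tag{1}$$

Let $Z=\{p=0,\ z=0\}$. We use the contactomorphisms

$$T_u(q,p,z)=(q,p,z+u),\qquad \tau_{(a,b)}(q,p,z)=(q+a,\ p+b,\ z+b\cdot q),$$
$$\delta_r(q,p,z)=(rq,rp,r^2z),\qquad \iota(q,p,z)=(q,-p,-z).$$

Locally contact homeomorphisms are closed under restriction to open sets and under composition. They are also closed under inversion. Indeed, if $\varphi_k\to\varphi$ on a closed ball about $x$, then by degree theory the images of the ball eventually contain a fixed neighbourhood of $\varphi(x)$. On that neighbourhood $\varphi_k^{-1}\to\varphi^{-1}$ uniformly.

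For continuous maps $a,b:S^n\to\mathbb R^{2n+1}$ with disjoint images, let $\operatorname{lk}(a,b)\in\mathbb Z/2$ be their linking number. It is symmetric, is unchanged by $C^0$-small perturbations, and depends only on the homology class of $b$ in the complement of $a$. For a homotopy $b_t$, the sum $\operatorname{lk}(a,b_0)+\operatorname{lk}(a,b_1)$ is the intersection number of $a$ with the cylinder traced by $b_t$. All homology has $\mathbb Z/2$ coefficients.

An **unknot** is a Legendrian sphere in $\mathbb R^{2n+1}$ that is Legendrian isotopic to

$$S=\{(q,\ 2\eta q,\ -\tfrac23\eta^3):\ |q|^2+\eta^2=1\}.$$

**Lemma 1.** *Let $\Omega$ be a ball about $0$. A contact embedding $\psi:\Omega\to\mathbb R^{2n+1}$ maps unknots to unknots and preserves linking numbers.*

*Proof.* After composing with maps $T_u$ and $\tau_w$, assume $\psi(0)=0$. Since $d\psi_0$ preserves $\{dz=0\}$, Taylor's formula shows that the contact embeddings $\delta_t^{-1}\psi\delta_t$, $t\in(0,1]$, extend smoothly to $t=0$.

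The limit has the form $(v,z)\mapsto(Pv,\ cz+Q(v))$. Here $P$ is linear and conformally symplectic with factor $c\neq0$, and $Q$ is a quadratic form determined by $P$. These maps form a group with two components, containing $\mathrm{id}$ and $\iota$. So $\psi$ is isotopic through contact embeddings to $\mathrm{id}$ or to $\iota$. Finally, $\iota(S)=S$. ∎

**Lemma 2.**

1. *There are unknots in any neighbourhood of $0$ that agree with $Z$ near $0$. There are also unknots that agree with $Z$ in any given ball.*
2. *Let $L$ be a topologically embedded $n$-sphere that agrees with $Z$ in a ball $W$ centred on $Z$, and suppose $\Sigma=\delta_rT_uS\subset W$. If $0<u<\frac23$, then $\Sigma$ generates $H_n(W\setminus Z)$ and $\operatorname{lk}(L,\Sigma)=1$. If $u>\frac23$, then $\operatorname{lk}(L,\Sigma)=0$.*

*Proof.* (1) Near its point $(q,\eta)=(0,1)$, the sphere $S$ is the 1-jet of a function $f$, which we extend to $\mathbb R^n$. Apply $(q,p,z)\mapsto(q,p-df,z-f)$ and dilate.

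(2) The sphere $T_uS$ meets $\{p=0\}$ at the heights $u$ and $u\pm\frac23$. For $0<u<\frac23$ it therefore misses $Z$ and meets $\{p=0,\ z<0\}$ in one point, transversally. So $\Sigma$ is homologous in $W\setminus Z$ to the boundary of a small normal disc of $Z$. For $u>\frac23$, it lies in the convex set $W\cap\{z>0\}$. ∎

We call $\delta_rT_{1/3}S$ a **meridian**.

## 3. Linking of unknots

Let $A_t=a_t(S^n)$, $t\in[0,1]$, be a smooth isotopy of unknots. Its **speed** is the function $\alpha(\partial_ta_t)$. Let $B$ be another unknot, and set

$$\Delta=\{(t,u):A_t\cap T_uB\ne\emptyset\},\qquad \operatorname{lk}(t,u)=\operatorname{lk}(A_t,T_uB)\quad\text{for }(t,u)\notin\Delta.$$

**Proposition 3.**

(a) *If the speed has absolute value less than $\varepsilon$ and $\{0,1\}\times[-\varepsilon,\varepsilon]$ misses $\Delta$, then $\operatorname{lk}(0,0)=\operatorname{lk}(1,0)$.*

(b) *Suppose that the speed is negative, that $u_0<u_1<u_2$, and that the broken lines*
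$$(0,u_0)\to(1,u_0)\to(1,u_1)\qquad\text{and}\qquad(0,u_1)\to(0,u_2)\to(1,u_2)$$
*miss $\Delta$. Then $\operatorname{lk}(0,u_1)=\operatorname{lk}(1,u_1)$.*

(c) *Suppose that $a_t$ is a smooth loop, that every $A_t$ is disjoint from $B$, and that $\operatorname{lk}(A_t,B)=1$. Then the loop of Lagrangian planes $t\mapsto da_t(T_xS^n)$ has Maslov index zero for every $x\in S^n$.*

A function $F(q,\eta)$ on $S^n\times\mathbb R^N$, with $0$ a regular value of $\partial_\eta F$, *generates* the Legendrian $\{(q,\partial_qF,F):\partial_\eta F=0\}\subset J^1S^n$. It is *linear at infinity* if it equals a nonzero linear function of $\eta$ outside a compact set. We use two standard results.

**Persistence** (Chekanov [Ch]; for this version see [JT] and [ST, §3]). Suppose that the initial member of an isotopy of closed Legendrians in $J^1S^n$ has a generating family $F$ that is linear at infinity. Then the isotopy is generated by a smooth path of families which starts at $F\oplus Q$ and agrees with $F\oplus Q$ outside a compact set. Here $Q$ is a nondegenerate quadratic form in additional fibre variables.

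**Index formula** (see [V]). Consider a path of fibre-critical points of a path of generating families, with $\partial^2_\eta F$ nondegenerate at both ends. The change in the index of $\partial_\eta^2F$ equals, up to a universal sign, the Maslov index of the path of tangent planes relative to the vertical $\{dq=0\}$.

*Proof of Proposition 3.* The hypotheses are open in $B$. By Sard's theorem, after replacing $B$ by $\tau_wB$ for a small generic $w$, the projections of $A_0$ and $A_1$ to $\mathbb R^{2n}$ are transverse to that of $B$.

*The difference function.* Regard $J^1\mathbb R^n$ as an open subset of $J^1S^n$. Choose a smooth function $m(q,s)$ that equals $|q|^2+s^2-1$ near the closed unit ball, is positive outside that ball, equals $1$ outside a compact set, and satisfies $\int_0^{\pm\infty}(m-1)\,ds=0$. Then $\int_0^\eta m(q,s)\,ds$ is linear at infinity and generates $S$.

Applying persistence to isotopies starting at $S$, we obtain families $F_t$ for $A_t$ and $G$ for $B$. Put

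$$D_t(q,\eta,\eta')=F_t(q,\eta)-G(q,\eta').$$

The function $\partial_tD_t$ is bounded, and $|\nabla D_t|$ has a positive lower bound outside a compact set, uniformly in $t$. The critical points of $D_t$ with value $u$ correspond to pairs $(a,b)\in A_t\times B$ with $a=T_ub$. At such a point, $\partial_tD_t$ is the speed at $a$. By transversality, $D_0$ and $D_1$ are Morse functions.

Let $\chi$ be a compactly supported function of $(t,q,\eta,\eta')$, with values in $[0,1]$, equal to $1$ near the compact set $\{\nabla D_t=0\}$. Its support may be taken arbitrarily close to that set. The vector field

$$-(1-\chi)\,\partial_tD_t\,\frac{\nabla D_t}{|\nabla D_t|^2}$$

is bounded, so it generates an isotopy $\rho_t$. The functions $\widetilde D_t=D_t\circ\rho_t$ satisfy

$$\partial_t\widetilde D_t=(\chi\,\partial_tD_t)\circ\rho_t. \tag{2}$$

The sets $E(t,u)=\{\widetilde D_t\le u\}$ have two properties.

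(i) If $\{t\}\times[u,u']$ misses $\Delta$, then $E(t,u)\subset E(t,u')$ is a homotopy equivalence. This follows from the gradient flow of $D_t$.

(ii) If $D_t\neq u$ on $\operatorname{supp}\chi$, then $E(t,u)$ does not depend on $t$. Indeed, $\partial_t\widetilde D_t$ vanishes near $\{\widetilde D_t=u\}$, so each function $t\mapsto\widetilde D_t(e)$ is either always or never equal to $u$. The hypothesis can be arranged whenever $[0,1]\times\{u\}$ misses $\Delta$.

For large $R$, the set $E_-=E(t,-R)$ is independent of $t$, by (ii). Define

$$V(t,u)=H_*(E(t,u),E_-).$$

For $t\in\{0,1\}$ and $(t,u)\notin\Delta$, this is the homology of a finite complex with one generator for each critical point below $u$. These correspond to the intersections of $A_t$ with the half-cylinder $\bigcup_{s<u}T_sB$, all of which are transverse. Hence

$$\dim V(t,u)\equiv\operatorname{lk}(t,u)\pmod 2. \tag{3}$$

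*Part (a).* Choose $\chi$ supported where $|\partial_tD_t|<\varepsilon$. By (2),
$$E(0,-\varepsilon)\subset E(1,0)\subset E(0,\varepsilon).$$
By (i), the composite induces an isomorphism between groups isomorphic to $V(0,0)$. So $\dim V(1,0)\ge\dim V(0,0)$. The reverse inequality follows in the same way, and (3) gives the claim.

*Part (b).* Choose $\chi$ supported where $\partial_tD_t<0$ and $D_t\ne u_0,u_2$. Then $E(t,u)$ increases in both variables. Consider
$$V(0,u_0)\to V(0,u_1)\to V(1,u_1)\to V(1,u_2).$$
By (i) and (ii), applied along the two broken lines, both composites of two consecutive arrows are isomorphisms. So the middle arrow is an isomorphism, and (3) applies.

*Part (c).* Let $\mu$ be the Maslov index, which is independent of $x$. There are finitely many pairs $(a,b)\in A_0\times B$ with the same projection. After a linear symplectic change of coordinates, lifted to $\mathbb R^{2n+1}$, the tangent planes at each pair are graphs of symmetric matrices $P_a,P_b$.

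Apply the construction to the loop traversed $l$ times, with $t\in[0,l]$. For $t=0,l$, the critical point of $D_t$ corresponding to $(a,b)$ has index

$$\operatorname{ind}\partial_\eta^2F_t+\operatorname{ind}(-\partial_{\eta'}^2G)+\operatorname{ind}(P_a-P_b).$$

Apply the index formula along fixed paths in $A_0$ and $B$. It shows that any two indices of $D_0$ differ by at most a constant $C_0$ independent of $l$. Applied in the $t$-direction, it shows that corresponding indices of $D_0$ and $D_l$ differ by $\pm l\mu$.

By (ii) and (3), $V(l,0)=V(0,0)\ne0$ as graded spaces. So $D_0$ and $D_l$ have critical points of the same index. Therefore $l|\mu|\le C_0$ for every $l$, and $\mu=0$. ∎

## 4. Local rigidity of the image of a Legendrian

**Local model.** Let $\varphi$ be locally contact, $\Lambda$ a Legendrian, and $x\in\Lambda$. Choose Darboux charts in which $x=0$, $\varphi(x)=0$ and $\Lambda=Z$. On a ball $\Omega$ about $0$, the map $\varphi$ is a uniform limit of contact embeddings $\varphi_k:\Omega\to\mathbb R^{2n+1}$.

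Choose an unknot $A\subset\Omega$ that agrees with $Z$ near $0$, and put $L=\varphi(A)$. This topological sphere agrees with $\varphi(\Lambda)$ near $0$. By Lemma 1, it is a uniform limit of the unknots $\varphi_k(A)$.

**Proposition 4.** *For every neighbourhood $W$ of $0$ there is $\varepsilon>0$ with the following property. Let $\theta_t$, $t\in[0,1]$, be a contact isotopy of $\mathbb R^{2n+1}$ starting at the identity, whose Hamiltonian satisfies $|H_t|<\varepsilon$ on $\theta_t(L)$ for all $t$. Then $\theta_1(L)$ meets $W$.*

*Proof.* We may assume that $W$ is an open ball. Take a meridian $\Sigma$ so small that $\varphi(\Sigma)\subset W$ and $\operatorname{lk}(A,\Sigma)=1$. Since $\varphi$ is injective, $\varphi(\Sigma)$ misses $L$. For a fixed large $i$, the unknot $B=\varphi_i(\Sigma)$ therefore lies in $W\setminus L$, and

$$\operatorname{lk}(L,B)=\operatorname{lk}(\varphi_iA,\varphi_i\Sigma)=\operatorname{lk}(A,\Sigma)=1.$$

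Choose $\varepsilon$ such that $T_uB\subset W\setminus L$ for $|u|\le\varepsilon$.

Suppose that $\theta_1(L)$ misses $W$. By compactness, the isotopy $A_t=\theta_t\varphi_k(A)$ satisfies the hypotheses of Proposition 3(a) for all large $k$. Hence $\operatorname{lk}(\theta_1L,B)=\operatorname{lk}(L,B)=1$. This is impossible, because $B$ is contractible in $W$. ∎

**Corollary 5.** *Let $\varphi$ be locally contact, $\Lambda$ a Legendrian of class $C^1$, and $y\in\varphi(\Lambda)$. Let $g,h$ vanish on $\varphi(\Lambda)$ near $y$.*

1. *If $h$ is smooth, the trajectory of $X_h$ through $y$ stays in $\varphi(\Lambda)$ for small positive and negative times.*
2. *If $g$ and $h$ are $C^1$, then $dg(X_h)(y)=0$.*

*Proof.* In suitable Darboux coordinates, a $C^1$ Legendrian is the 1-jet of a $C^2$ function $f$. It is the image of $Z$ under $(q,p,z)\mapsto(q,p+df,z+f)$, and smoothing $f$ shows that this map is locally contact. So we may assume that $\Lambda$ is smooth and use the local model, with $y=0$. After multiplication by a cutoff function, $h$ is compactly supported and vanishes on all of $L$.

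(1) Let $\theta^t$ be the flow of $X_h$. By equation (1), $h$ vanishes on every $\theta^t(L)$. By Proposition 4, the compact set $\theta^t(L)$ meets every neighbourhood of $0$, so it contains $0$. Thus $\theta^{-t}(0)\in L$ for all $t$.

(2) Suppose not. Changing the sign of $g$ if necessary, $dg(X_h)(0)>0$. Choose smooth functions $h_i\to h$ in $C^1$, supported in a fixed compact set, with flows $\theta_i^t$. Then $X_{h_i}\to X_h$ uniformly. Write $W_\rho$ for the ball of radius $\rho$ about $0$. There are $\rho,\kappa,b>0$ such that, for all large $i$:

- $g=0$ on $L\cap W_{2\rho}$, and $dg(X_{h_i})\ge\kappa$ on $W_{2\rho}$;
- $|X_{h_i}|\le b$ and $|\partial_zh_i|\le b$ everywhere.

Put $s=\rho/b$. If $w\in L$ and $\theta_i^s(w)\in W_\rho$, then the whole trajectory from $w$ lies in $W_{2\rho}$, so $g(\theta_i^s(w))\ge\kappa s$. Thus $\theta_i^s(L)$ misses the fixed neighbourhood $W_\rho\cap\{g<\kappa s\}$ of $0$.

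On the other hand, equation (1) gives $|h_i|\le e^{bs}\max_L|h_i|$ on $\theta_i^t(L)$ for $0\le t\le s$. This bound tends to $0$, contradicting Proposition 4. ∎

## 5. Proof of Theorem A

### Normal forms

We include a proof of the following classical reduction.

**Lemma 6.** *Let $C$ be coisotropic of codimension $c$, and let $x\in C$. There are Darboux coordinates centred at $x$ in which*

- *$C=\{p_1=\dots=p_c=0\}$, if $x$ is regular;*
- *$C=\{p_1=\dots=p_{c-1}=0,\ z=f(q'',p'')\}$, if $x$ is singular. Here $(q'',p'')$ are the last $m=n-c+1$ pairs of coordinates, $f(0)=0$ and $df(0)=0$.*

*Proof.* If $\mathcal K_x=0$, then $C$ is open or is a hypersurface tangent to $\xi_x$, and the claim is clear.

Otherwise choose $h$ vanishing on $C$ with $X_h(x)\ne0$. Take coordinates with $X_h=\partial_t$ and a contact form invariant under $\partial_t$. This form is $\beta-P\,dt$, where $\beta$ and $P$ live on a $2n$-dimensional transversal and $P$ vanishes on $C$. The contact condition at $x$ says that $\beta\wedge(d\beta)^{n-1}\wedge dP\ne0$.

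So $\beta$ restricts to a contact form $\beta_0$ on $\{P=0\}$, and the kernel of $d\beta|_{\ker\beta}$ is a line field transverse to $\{P=0\}$. By Cartan's formula, flows along this line field preserve $\ker\beta$. Hence $\beta=a\,\pi^*\beta_0$, where $a>0$ and $\pi$ is the projection along the line field.

Take $q_1=t$, $p_1=P/a$, and Darboux coordinates for $\beta_0$. Since $\partial_{q_1}$ is tangent to $C\subset\{p_1=0\}$, locally $C=\mathbb R\times\{0\}\times C_1$. Here $C_1\subset\mathbb R^{2n-1}$ is coisotropic of codimension $c-1$, and it is singular at $0$ exactly when $C$ is. Conclude by induction. ∎

In the regular form, the local leaves are the $c$-dimensional **plaques** spanned by $\partial_{q_1},\dots,\partial_{q_c}$. Each plaque is the intersection of two Legendrians contained in $C$. To see this, multiply $\mathbb R^c$ by two Legendrians of $\mathbb R^{2(n-c)+1}$ that meet in exactly one point. For $c=n$, both are that point.

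In the singular form, $m=0$ means that $C$ is Legendrian. For $m\ge1$, identify $C$ locally with $\mathbb R^{c-1}\times\mathbb R^{2m}$. Then $\alpha|_C$ is the pullback of $\lambda=df-p''\cdot dq''$, and $d\lambda$ is symplectic. By equation (1), $X_{z-f}$ restricts to the vector field $Y$ on $\mathbb R^{2m}$ with $d\lambda(Y,\cdot)=\lambda$. Therefore:

- The local leaves are the products of $\mathbb R^{c-1}$ with orbits of $Y$.
- The singular set is $\mathbb R^{c-1}\times\{Y=0\}$, and it is nowhere dense.
- Since $\mathcal L_Yd\lambda=d\lambda$, the matrix $DY(0)-\frac12I$ is infinitesimally symplectic. So the spectrum of $DY(0)$ is symmetric under $\mu\mapsto1-\mu$, and at least $m$ eigenvalues have positive real part.

### Part (1)

In every case, a dense set of points of $C$ lie on Legendrians contained in $C$. By Corollary 5(2), the continuous function $dg(X_h)$ vanishes on a dense subset of $C'$, hence on $C'$.

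If $C'$ is a $C^1$ submanifold, let $g$ and $h$ run through local defining functions. The vectors $X_h$ span $(TC'\cap\xi')^\perp$, and we have shown that they are tangent to $C'$. ∎

### Part (2)

Now $C'$ is smooth and coisotropic of the same codimension $c$, so the situation is symmetric in $\varphi$ and $\varphi^{-1}$. The cases where $C$ is open or Legendrian are immediate, and we exclude them.

**Step 1.** *Let $\gamma$ be a trajectory in $C'$ of a field $X_h$ with $h|_{C'}=0$. As long as $\varphi^{-1}\circ\gamma$ remains in a regular chart of $C$, it stays in one plaque.*

Write the plaque through $\varphi^{-1}(\gamma(t_0))$ as $\Lambda_1\cap\Lambda_2$, with $\Lambda_i\subset C$ Legendrian. Since $h$ vanishes on both $\varphi(\Lambda_i)$, Corollary 5(1) gives $\gamma(t)\in\varphi(\Lambda_1)\cap\varphi(\Lambda_2)$ for $t$ near $t_0$. So the plaque is locally constant in $t$.

**Step 2.** *If $x$ is regular, then so is $\varphi(x)$.*

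Suppose that $\varphi(x)$ is singular. Use the singular form of $C'$ at $\varphi(x)$, on a product neighbourhood so small that $\varphi^{-1}$ maps it into a regular chart at $x$. Let $\Pi$ be the plaque through $x$. All sets below are taken near $x$ or $\varphi(x)$. We use the invariant manifold theorems [K] for $Y$ at $0$.

Suppose first that $DY(0)$ has at least two eigenvalues with positive real part, counted with multiplicity. The local unstable manifold $W^u$ then has dimension at least $2$, and its points tend to $0$ in backward time. By Step 1 and continuity, $\varphi^{-1}(\mathbb R^{c-1}\times W^u)\subset\Pi$. This is a continuous injection of a manifold of dimension at least $c+1$ into one of dimension $c$, which is impossible.

Otherwise $m=1$, so $c=n$, and the eigenvalues satisfy $\mu_1\ge1$ and $\mu_2\le0$. There are two $C^1$ curves $W_1,W_2$ tangent to $Y$ that cross transversally at $0$: the unstable curve, and a stable or centre curve. The form $\lambda=d\lambda(Y,\cdot)$ vanishes on both. So $\Lambda'_i=\mathbb R^{c-1}\times W_i$ are $C^1$ Legendrians in $C'$.

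The sets $\varphi^{-1}(\Lambda_i')\subset C$ are closed near $x$. By Corollary 5(1) for $\varphi^{-1}$, they are locally invariant under $X_{p_1},\dots,X_{p_c}$, which are the fields $-\partial_{q_1},\dots,-\partial_{q_c}$. So both contain a neighbourhood of $x$ in $\Pi$. Then $\varphi$ injects a $c$-dimensional disc into $\Lambda_1'\cap\Lambda_2'=\mathbb R^{c-1}\times\{0\}$, which is again impossible.

**Step 3.** *Regular leaves.*

By Step 2 and symmetry, the singular sets correspond. Step 1 and symmetry then show that $\varphi$ and $\varphi^{-1}$ map small pieces of plaques into plaques. So regular leaves map onto regular leaves.

**Step 4.** *Singular leaves.*

Let $x$ be singular. Take singular forms at $x$ and $\varphi(x)$, with vector fields $Y$ and $Y'$. Let $N_1\times N_2\subset\mathbb R^{c-1}\times\mathbb R^{2m}$ be a product of small balls about $x$, and let $\Phi$ be the $\mathbb R^{2m}$-component of $\varphi$ on it. It suffices to show that $\Phi(a,0)$ does not depend on $a\in N_1$.

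Since $DY(0)$ has an eigenvalue with positive real part, $Y$ has a nonconstant trajectory $\gamma:(-\infty,0]\to N_2$ tending to $0$. By Step 3, the map $(a,t)\mapsto\Phi(a,\gamma(t))$ sends small open sets into short arcs of nonconstant orbits of $Y'$. Its domain is simply connected, so

$$\Phi(a,\gamma(t))=\zeta(s(a,t))$$

for one maximal nonconstant trajectory $\zeta:J\to\mathbb R^{2m}$ of $Y'$ in the chart and a continuous function $s$.

As $t\to-\infty$, the left side tends to $\Phi(a,0)$. This is a zero of $Y'$, because the singular sets correspond, so it does not lie on $\zeta$. Hence $s(a,t)$ tends to an end of $J$, and $\Phi(a,0)$ is the limit of $\zeta$ at that end. The continuous map $\Phi(\cdot,0)$ thus takes at most two values, so it is constant.

Singular leaves therefore map into singular leaves, and by symmetry onto them. ∎

## 6. Proof of Theorem B

Suppose first that $\varphi$ is positive near a regular point of $C$. Use Lemma 6 at this point and at its image, composing with $\iota$ if necessary so that the charts preserve coorientations. Both $C$ and $C'$ become $\{p=0\}$, with plaques $T_sZ$. By Theorem A, near $0$ the map $\varphi$ takes $T_sZ$ to $T_{\sigma(s)}Z$, where $\sigma$ is a germ of homeomorphism of $(\mathbb R,0)$. We must show that $\sigma$ is increasing.

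If not, then $\nu(t)=\sigma(-t)$ is increasing. Take $A$ as in the local model and put $L_t=\varphi(T_{-t}A)$. There is a ball $W$ about $0$ in which $L_t$ agrees with $T_{\nu(t)}Z$ for all small $t$.

Fix a small $r$, and let $B=\delta_rT_{2/3}S\subset W$. By Lemma 2, translated vertically, the following holds for small $t$ and $u$. The spheres $L_t$ and $T_uB$ are disjoint when $u\ne\nu(t)$, and

$$\operatorname{lk}(L_t,T_uB)=\begin{cases}1,&u<\nu(t),\\0,&u>\nu(t).\end{cases}$$

Choose small numbers $0<t_1<t_2<t_3<t_4$, and put $u_0=0$, $u_1=\nu(t_2)$, $u_2=\nu(t_4)$. The broken line $(t_1,u_0)\to(t_3,u_0)\to(t_3,u_1)$ lies in $\{u<\nu(t)\}$. The broken line $(t_1,u_1)\to(t_1,u_2)\to(t_3,u_2)$ lies in $\{u>\nu(t)\}$.

For large $k$, disjointness and linking numbers along these lines are unchanged when $L_t$ is replaced by $\varphi_k(T_{-t}A)$. This isotopy has negative speed, because $\varphi_k$ preserves coorientations. Proposition 3(b), applied on $[t_1,t_3]$, gives $0=1$. So $\sigma$ is increasing. The negative case follows by reversing the coorientation of $\xi'$.

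It remains to prove the dichotomy. Passing to a subsequence shows that $\varphi$ is positive or negative near each point. Suppose that it is both near some point. Then the identity $\varphi^{-1}\circ\varphi$ is negative there, so $\iota$ is positive near $0$. But $\iota$ preserves $\{p=0\}$ and sends $T_sZ$ to $T_{-s}Z$, contradicting what we just proved. The sign is therefore well defined and locally constant, hence constant. ∎

## 7. Proof of Theorem C

Use the local model, and suppose that $P=dj_0(\mathbb R^n)$ is not contained in $\xi_0=\mathbb R^{2n}\times\{0\}$. Then $P_0=P\cap\xi_0$ has dimension $n-1$. Let $\omega$ be the symplectic form on $\mathbb R^{2n}$.

*A horizontal motion across $P$.* Choose $v\in P_0^\omega\setminus P_0$, and put $\ell=\omega(v,\cdot)$. In the symplectic space $v^\omega/\mathbb Rv$, the image of $P_0$ has half dimension, so it has a Lagrangian complement. This gives a Lagrangian plane $\Theta\ni v$ with $\Theta\oplus P_0=\ker\ell$.

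The function $q_1$ on $S$ has a unique maximum point. The tangent plane there is spanned by $\partial_{p_1},\partial_{q_2},\dots,\partial_{q_n}$. Take a linear symplectic map sending this plane to $\Theta$ and $\partial_{p_1}$ to $v$, lift it to $\mathbb R^{2n+1}$, and translate. We obtain an unknot $B$ whose projection $\bar b:S^n\to\mathbb R^{2n}$ has these properties: $\ell\circ\bar b$ vanishes at exactly one point $x_0$, $\bar b(x_0)=0$, and the tangent plane at $x_0$ is $\Theta$.

Let $w$ be a small multiple of a vector outside $\ker\ell$, and put

$$\Gamma(x,t)=(\bar b(x)+(2t-1)w,\ 0)\in\mathbb R^{2n+1},\qquad t\in[0,1].$$

If $\Gamma(x,t)\in P$, then $\ell(\bar b(x))$ is small, so $x$ is near $x_0$. By the inverse function theorem, $\Gamma$ meets $P$ only at $(x_0,\frac12)$, and it does so transversally.

Let $B_t=\tau_{(2t-1)w}B$, with the corresponding parametrization $b_t$. Let $\kappa$ be a strict bound for the absolute value of its speed. Then the speed of $\delta_rB_t$ is bounded by $\kappa r^2$.

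*Rescaling.* Below, $r^{-1}$ denotes Euclidean scalar multiplication. As $r\to0$:

- $r^{-1}T_u\delta_rb_t(x)\to\Gamma(x,t)$, uniformly in $x$, $t$ and $|u|\le\kappa r^2$;
- $r^{-1}j(rs)\to dj_0(s)$, uniformly for $s$ in compact sets.

Moreover, $|j(s)|\ge\mathrm{const}\cdot|s|$ for small $s$, and the rest of $L$ stays away from $0$. So there is $R>0$ such that, for small $r$, only the part $|s|<R$ of $r^{-1}L$ comes within distance $1$ of $\Gamma$.

It follows that, for small $r$, the sphere $L$ misses $T_u\delta_rB_0$ and $T_u\delta_rB_1$ for all $|u|\le\kappa r^2$. It also follows that $\operatorname{lk}(L,\delta_rB_0)+\operatorname{lk}(L,\delta_rB_1)$ is the mod 2 degree over $0$ of the map

$$(s,x,t)\mapsto r^{-1}j(rs)-r^{-1}\delta_rb_t(x)$$

on $\{|s|\le R\}\times S^n\times[0,1]$. This map converges uniformly to $dj_0(s)-\Gamma(x,t)$, whose only zero is interior and nondegenerate. So the two linking numbers differ.

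Fix such an $r$. Both conclusions remain true when $L$ is replaced by $\varphi_k(A)$ with $k$ large. This contradicts Proposition 3(a) for the isotopy $\delta_rB_t$, the fixed unknot $\varphi_k(A)$, and $\varepsilon=\kappa r^2$. ∎

## 8. Proof of Theorem D

Since $H_1(\Lambda;\mathbb Z)$ is finitely generated, it suffices to fix a smooth loop $\gamma$ in $\Lambda$ and show that $\varphi_k\circ\gamma$ has Maslov index zero for large $k$. We may traverse $\gamma$ twice, so that $T\Lambda$ is trivial along $\gamma$ and $TK$ is trivial along $\varphi\circ\gamma$.

Exponential charts along $\gamma$ and a 1-jet neighbourhood of $\Lambda$ give a smooth loop of Darboux charts $e_t:\Omega\to M$, with $e_t(0)=\gamma(t)$ and $e_t^{-1}(\Lambda)=Z\cap\Omega$.

Similarly, exponential charts along a smooth approximation of $\varphi\circ\gamma$ give a loop of open embeddings $\mathbb R^n\to K$ whose images contain $\varphi(\gamma(t))$. These induce contact embeddings $e'_t:J^1\mathbb R^n\to J^1K$ that preserve zero sections and vertical polarizations.

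After shrinking $\Omega$, the maps $\psi_{k,t}=(e'_t)^{-1}\varphi_ke_t$ are defined on $\Omega$ for large $k$. They converge uniformly, also in $t$, to $\psi_t=(e'_t)^{-1}\varphi e_t$. All their images lie in one ball $W$ about $0$, and $\psi_t^{-1}(Z)=Z\cap\Omega$.

Let $B$ be an unknot agreeing with $Z$ in $W$, and let $\Sigma\subset\Omega$ be a meridian. The set $\psi_t(\Omega)$ contains a ball $W_1$ centred on $Z$, and the inclusion $W_1\setminus Z\subset W\setminus Z$ is a homotopy equivalence. Thus

$$(\psi_t)_*:H_n(\Omega\setminus Z)\to H_n(W\setminus Z)=\mathbb Z/2$$

is onto, and $\operatorname{lk}(\psi_t\Sigma,B)=1$. For large $k$, Proposition 3(c) therefore applies to the loop of unknots $\psi_{k,t}|_\Sigma$.

For a Lagrangian plane $\Theta\subset\xi_x$ with $x\in\Omega$, the Maslov index of $t\mapsto d\psi_{k,t}(\Theta)$ is independent of $(x,\Theta)$, by connectedness. It vanishes for $\Theta=T_x\Sigma$. For $\Theta=T_0Z$ it is the Maslov index of $\varphi_k\circ\gamma$. This proves the first statement.

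Now let $n\le2$, and work on one component of $\Lambda$. The Maslov class detects $\pi_1(U/O)=\mathbb Z$. This settles $n=1$. For $n=2$, it shows that the Gauss map factors up to homotopy through the collapse $\Lambda\to S^2$ onto the top cell.

The map $\pi_2(U/O)\to\pi_2(BO)=\mathbb Z/2$ is an isomorphism. So the Gauss map is null-homotopic if $w_2$ of the associated virtual bundle vanishes. That bundle is $T\Lambda-\varphi^*TK$, because $\varphi_k|_\Lambda$ followed by the projection to $K$ is homotopic to $\varphi|_\Lambda$. Its class $w_2$ vanishes, since the Stiefel–Whitney classes of closed manifolds are homotopy invariants. ∎

## References

[AIKL] T. Asano, Y. Ike, C. Kuo, W. Li, *$C^0$-rigidity of Legendrians and coisotropics via sheaf quantization*, arXiv:2510.01746.

[Ch] Yu. Chekanov, *Critical points of quasi-functions and generating families of Legendrian manifolds*, Funct. Anal. Appl. 30 (1996).

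[CN] V. Chernov, S. Nemirovski, *Legendrian links, causality, and the Low conjecture*, Geom. Funct. Anal. 19 (2010).

[CFP] V. Colin, E. Ferrand, P. Pushkar, *Positive isotopies of Legendrian submanifolds and applications*, Int. Math. Res. Not. (2017).

[DS1] G. Dimitroglou Rizell, M. Sullivan, *$C^0$-limits of Legendrians and positive loops*, arXiv:2212.09190.

[DS2] G. Dimitroglou Rizell, M. Sullivan, *$C^0$-limits of Legendrian knots and contact non-squeezing*, arXiv:2201.04579.

[DS3] G. Dimitroglou Rizell, M. Sullivan, *The persistence of the Chekanov–Eliashberg algebra*, Selecta Math. 26 (2020).

[G] S. Guillermou, *The Gromov–Eliashberg theorem by microlocal sheaf theory*, preprint (2013).

[Hu] Y. Huang, *On Legendrian foliations in contact manifolds I: singularities and neighborhood theorems*, Math. Res. Lett. 22 (2015).

[HLS] V. Humilière, R. Leclercq, S. Seyfaddini, *Coisotropic rigidity and $C^0$-symplectic geometry*, Duke Math. J. 164 (2015).

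[JT] J. Jordan, L. Traynor, *Generating family invariants for Legendrian links of unknots*, Algebr. Geom. Topol. 6 (2006).

[K] A. Kelley, *The stable, center-stable, center, center-unstable, unstable manifolds*, J. Differential Equations 3 (1967).

[RZ] D. Rosen, J. Zhang, *Chekanov's dichotomy in contact topology*, arXiv:1808.08459.

[ST] J. Sabloff, L. Traynor, *Obstructions to Lagrangian cobordisms between Legendrians via generating families*, Algebr. Geom. Topol. 13 (2013).

[SS] B. Serraille, M. Stokić, *$C^0$-contact geometry of surfaces in 3-manifolds*, arXiv:2509.02430.

[St] M. Stokić, *$C^0$-flexibility of Legendrian discs in $\mathbb R^5$*, arXiv:2406.04194.

[T] L. Traynor, *Generating function polynomials for Legendrian links*, Geom. Topol. 5 (2001).

[U] M. Usher, *Local rigidity, contact homeomorphisms, and conformal factors*, arXiv:2001.08729.

[V] C. Viterbo, *Intersection de sous-variétés lagrangiennes, fonctionnelles d'action et indice des systèmes hamiltoniens*, Bull. Soc. Math. France 115 (1987).
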